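\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title[Large deviations across phase transitions]{Large deviations of conservative lattice gases across phase transitions}
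\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a full dynamical large deviations principle for the density and current of gradient lattice gases whose hydrodynamic limit is a Stefan problem. The result covers the facilitated exclusion process, melting and annihilation models in every dimension, and a lattice gas with Ising equilibrium at every temperature. The initial configuration is arbitrary, and the dynamics need not be reversible. The rate function is the one predicted by macroscopic fluctuation theory. The lower bound rests on $L^1$-estimates for a skeleton equation with an $L^2$-control and a diffusivity that vanishes on whole intervals of densities.
\end{abstract}

\maketitle

\section{Introduction}

In this work we determine the dynamical large deviations of lattice gases that undergo a phase transition. A basic example is the facilitated exclusion process (FEP) on $\Z/N\Z$. A particle jumps at rate $N^2$ to an empty neighboring site, provided that its other neighbor is occupied. Below density $1/2$ the system freezes, and above it the system remains active. Blondel, Erignoux, and Simon \cite{BES} proved that the empirical density converges to the solution of the Stefan problem
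\begin{equation}\label{hydro}
\partial_t\rho=\Delta\Phi(\rho),
\end{equation}
for $\Phi(\rho)=(2\rho-1)_+/\rho$. The same equation is expected for a lattice gas below its critical temperature, with $\Phi$ constant on the interval of phase coexistence.

Macroscopic fluctuation theory \cite{MFT} predicts that a density $\rho$ and a time-integrated current $W$ are observed on the $d$-dimensional torus with probability $\exp(-N^dI_{\rho_0}(\rho,W))$, where
\begin{equation}\label{rate}
I_{\rho_0}(\rho,W)=\frac14\inf\Big\{\norm{g}^2_{L^2}\colon\ \rho_t=\rho_0-\nabla\cdot W_t,\ \ W_t=\int_0^t\big(\sqrt{\sigma(\rho)}\,g-\nabla\Phi(\rho)\big)\Big\}.
\end{equation}
Here $\sigma$ is the mobility, which for the FEP equals $(1-\rho)\Phi(\rho)$. The constraint in \eqref{rate} is the \emph{skeleton equation}
\begin{equation}\label{skel}
\partial_t\rho=\Delta\Phi(\rho)-\nabla\cdot\big(\sqrt{\sigma(\rho)}\,g\big).
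\end{equation}

A plateau of $\Phi$ obstructs both halves of the usual proof. The upper bound normally starts from a bound on the entropy dissipation $\int|\nabla\Phi(\rho)|^2/\sigma(\rho)$. For the FEP this quantity is infinite even for a classical solution of \eqref{hydro} with a moving front, since $\Phi(\rho)$ vanishes linearly there. The lower bound requires that every path of finite cost be approximated by paths that a regular perturbation makes typical. On a plateau, however, $\rho$ has no regularity, and \eqref{rate} is not convex.

Our starting point is the work of Dirr, Fehrman, and Gess \cite{DFG} on a conservative stochastic PDE for the symmetric simple exclusion process, where $\Phi(\rho)=\rho$ and $\sigma(\rho)=\rho(1-\rho)$. They show that \eqref{skel} is an $L^1$-contraction for every $g\in L^2$. The reason is that $\sqrt\sigma$ is $1/2$-H\"older continuous, so that the control only creates an error of the size of $\int|g|^2$ over the set $\{0<|\rho_1-\rho_2|<\delta\}$. They also remove the zeros of $\sigma$ by cutoffs in the density variable, and pay for the cutoffs with the dissipation in thin layers. We carry both ideas over to equations with plateaus.

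The first main result concerns an absorbing phase, in which $\Phi'$ and $\sigma$ both vanish. The regularization of \cite{DFG} at a fixed scale $\delta$ is not available there. We replace it by a regularization whose scale is proportional to the distance from the plateau.

\begin{thm*}[cf.\ Theorem~\ref{thm_unique}]
Under Assumption~\ref{as_coef}(A), for every $g\in L^2$, bounded weak solutions of \eqref{skel} satisfy the $L^1$-contraction property.
\end{thm*}

The second main result concerns phase coexistence. In this case $\sigma$ is positive on the plateaus, so the rough control acts where there is no diffusion. We do not prove uniqueness for \eqref{skel}. We instead construct feedback controls that are additive near the target path, and estimate the error through cutoffs at the zeros of $\sigma$. No regularity of $\Phi'$ is needed, which allows critical points.

\begin{thm*}[cf.\ Theorem~\ref{thm_approx}]
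Under Assumption~\ref{as_coef}(C), every path with $I_{\rho_0}<\infty$ is the limit, together with its cost, of the solutions driven by a sequence of continuous feedback controls.
\end{thm*}

The third main result is the large deviations principle. It holds for every gradient lattice gas whose stationary states determine such a pair $(\Phi,\sigma)$. We verify this for the three models of Definition~\ref{def_ex}.

\begin{thm*}[cf.\ Theorem~\ref{thm_ldp}, Proposition~\ref{prop_ex}]
Consider one of the following:
\begin{enumerate}
\item the facilitated exclusion process;
\item the exclusion process with melting or annihilation, in any dimension;
\item a lattice gas with an arbitrary finite-range Hamiltonian that exchanges particles with a diffusing layer, in any dimension and at any temperature.
\end{enumerate}
For any deterministic initial configurations with limiting profile $\rho_0$, the empirical density and current satisfy a large deviations principle with speed $N^d$ and good rate function \eqref{rate}.
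\end{thm*}

\subsection{Comments on applications and scope}
The contraction principle gives the large deviations of the density alone and of the current alone. The theorem also contains the hydrodynamic limit \eqref{hydro} from arbitrary initial configurations, with exponentially small error probability. For the FEP, the proof shows that $(1/2-\rho)_+$ is nonincreasing in time along every path of finite cost. A fluctuation can therefore change the way a frozen region melts, but cannot restore it.

The gradient condition is essential to our argument, so the standard Kawasaki dynamics for the Ising model is not covered. Neither are kinetically constrained models that have both blocked and active stationary states at the same density.

\subsection{Comments on the literature}
Large deviations from a diffusive hydrodynamic limit go back to Kipnis, Olla, and Varadhan \cite{KOV} and Donsker and Varadhan \cite{DV}, and were extended to the current by Bertini et al.\ \cite{BDGJL}. Nonconvex rate functions were treated by Quastel, Rezakhanlou, and Varadhan \cite{QRV}, Bertini, Landim, and Mourragui \cite{BLM}, Farfan, Landim, and Mourragui \cite{FLM}, and Bouley and Landim \cite{BL}. Bertini, Faggionato, and Gabrielli \cite{BFG} considered interacting lattice gases under a strong mixing condition. Fehrman and Gess \cite{FG} showed that uniqueness for the skeleton equation yields the lower bound for the zero range process, and Gess and Heydecker \cite{GH1,GH2} treated the porous medium equation. In all of these works the diffusivity is positive in the interior of the range of densities. Heydecker \cite{Hey} has shown that pathological paths can have finite cost in other models, so the validity of \eqref{rate} is not automatic.

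Hydrodynamic limits with phase transitions or free boundaries were proved by Rezakhanlou \cite{Rez}, Chayes and Swindle \cite{CS}, Funaki \cite{Fun}, Gravner and Quastel \cite{GQ}, and Landim and Valle \cite{LV}. For the FEP, which originates in \cite{RPV}, see \cite{BESS,BES,ESZ}. Its equilibrium fluctuations and moderate deviations in the active phase were studied in \cite{EZ,Zha}. To our knowledge, no large deviations principle was known for the FEP with a frozen phase, for the free boundary models in (2), or for a lattice gas as in (3) at phase coexistence.

Besides \cite{DFG}, we borrow the following ideas. The H\"older-$1/2$ argument descends from Yamada and Watanabe \cite{YW}. The doubling of variables, the chain rule, and the treatment of a plateau follow Kruzhkov \cite{Kru}, Alt and Luckhaus \cite{AL}, Otto \cite{Ott}, and Carrillo \cite{Car}, and the $H^{-1}$-estimate is classical \cite{BC}. Our two-block estimate is an exponential version of the quadratic test function argument of Varadhan \cite{Var}, used for Stefan problems in \cite{Fun,BES}. The relative entropy formulation of large deviations is that of \cite{Mar}.

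\subsection{Organization of the paper}
Section~\ref{sec_gas} defines the dynamics and verifies the hypotheses for the three models. Section~\ref{sec_skel} is deterministic and treats the skeleton equation. Section~\ref{sec_ldp} proves the large deviations principle.

\section{The lattice gases}\label{sec_gas}

Throughout, $T>0$ is fixed, $Q=[0,T]\times\TT^d$, and $c$ denotes a positive constant that may change from line to line. Unlabeled norms are those of $L^2(Q)$.

\subsection{The definition of the dynamics}
Let $S$ be a finite set, let $n\colon S\to\Z$ be nonconstant, and let $\cI=[n_-,n_+]$ be the convex hull of $n(S)$. For $\eta\in S^{\Z^d}$ we write $n_x=n(\eta_x)$. For a local function $f$, let $f_x$ be its translate by $x$, and let $f_x^\ell$ be the average of $f_y$ over $y\in x+\Lambda_\ell$, where $\Lambda_\ell=[-\ell,\ell]^d\cap\Z^d$. The limit $\bar f=\lim_{\ell\to\infty}f_0^\ell$ exists almost surely under every translation invariant measure. The letter $e$ ranges over the $2d$ unit vectors of $\Z^d$.

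\begin{assumption}\label{as_gas}
There are finitely many moves $\alpha$. Each has a local rate $c^\alpha\geq0$, a map $\eta\mapsto\eta^{0,\alpha}$ that reads and alters finitely many sites, and a direction $e_\alpha$ that is a unit vector or zero. Whenever $c^\alpha(\eta)>0$, the map changes $(n_x)_x$ by $\delta_{e_\alpha}-\delta_0$. With $\eta^{x,\alpha}$ the move translated to $x$, we set
\[
Lf(\eta)=\sum_{x,\alpha}c_x^\alpha(\eta)\big(f(\eta^{x,\alpha})-f(\eta)\big)\quad\text{and}\quad r^e=\sum_{\alpha\colon e_\alpha=e}c^\alpha .
\]
We assume the following.
\begin{enumerate}
\item[(G)] \emph{Gradient condition}: there is a local function $h$ with $r_0^e-r_e^{-e}=h_0-h_e$ for every $e$.
\item[(E)] \emph{Equation of state}: there are a nondecreasing Lipschitz function $\Phi$ on $\cI$ and a continuous function $\Sigma\geq0$ on $\Phi(\cI)$ with the following property, where $\sigma=\Sigma\circ\Phi$. If $\mu$ is a translation invariant probability measure with $\mu(Lf)=0$ for all local $f$, then $\mu$-a.s.\ $\bar h=\Phi(\bar n)$ and $\bar r^e=\sigma(\bar n)$ for every $e$.
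\end{enumerate}
\end{assumption}

\begin{assumption}\label{as_coef}
One of the following two conditions holds.
\begin{enumerate}
\item[(A)] \emph{Absorbing phase}: $\sigma$ is Lipschitz, and $\Phi=\sigma=0$ on an interval $P=[k_-,k_+]\subseteq\cI$, which may be a point. On each component of $\cI\setminus P$, the derivative $\Phi'$ is $1/2$-H\"older continuous and bounded below by a positive constant.
\item[(C)] \emph{Coexistence}: for $s(v)=(v-\Phi(n_-))(\Phi(n_+)-v)$, we have $s\circ\Phi>0$ on $(n_-,n_+)$ and $c^{-1}s\leq\Sigma\leq cs$ on $\Phi(\cI)$.
\end{enumerate}
\end{assumption}

Let $\PP_N$ be the law of the process with generator $N^2L$ on $\Z^d/N\Z^d$ during $[0,T]$, including the record of its moves. The empirical density and current act on functions $\phi$ and vector fields $V$ by
\[
\pi_t^N(\phi)=N^{-d}\sum_xn_x(t)\,\phi\Big(\frac xN\Big),\qquad W_t^N(V)=N^{-d-1}\sum V\Big(\frac{x+e_\alpha/2}{N}\Big)\cdot e_\alpha ,
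\]
where the second sum is over the moves $(x,\alpha)$ performed up to time $t$. We identify these objects with their sequences of real Fourier coefficients, and regard $(\pi^N,W^N)$ as an element of the Skorokhod space $\mathcal X=D([0,T];\R^{\mathbb N})$. The initial configurations are deterministic, and $\pi_0^N$ converges weakly to some $\rho_0\in L^\infty(\TT^d;\cI)$.

\begin{definition}\label{def_weak}
Let $F\in L^2(Q)^d$. A \emph{weak solution with flux $F$} is a weakly continuous map $\rho\colon[0,T]\to L^2(\TT^d;\cI)$ that satisfies $\partial_t\rho=\Delta\Phi(\rho)-\nabla\cdot F$ in distributions. Unless stated otherwise, its initial datum is $\rho_0$. Its \emph{current} is $W_t=\int_0^t(F-\nabla\Phi(\rho))$. The infimum in \eqref{rate} is over those $g\in L^2(Q)^d$ for which $\rho$ is a weak solution with flux $\sqrt{\sigma(\rho)}g$ and current $W$, and $\inf\emptyset=\infty$.
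\end{definition}

\subsection{Three examples}

\begin{definition}\label{def_ex}
We consider the following dynamics.
\begin{enumerate}
\item \emph{The FEP}: $d=1$, $S=\{0,1\}$, $n_x=\eta_x$, and $r^e=\eta_{-e}\eta_0(1-\eta_e)$.
\item \emph{Melting and annihilation}: $S=\{-1,0,1\}$ and $n_x=\eta_x$. For constants $c_+>0$ and $c_-\geq0$, a unit is moved from $0$ to $e$ at rate
\[
r^e=c_+\one_{\{\eta_0=1,\ \eta_e\leq0\}}+c_-\one_{\{\eta_0\geq0,\ \eta_e=-1\}}.
\]
Thus the two species perform exclusion dynamics and annihilate on contact, as in \cite{Fun}. When $c_-=0$, the negative particles are immobile ice.
\item \emph{A lattice gas with a diffusing layer}: $\eta_x=(\zeta_x,\omega_x)\in\{0,1\}^2$ and $n_x=\zeta_x+\omega_x$. The layer $\zeta$ performs symmetric simple exclusion, so $r^e=\zeta_0(1-\zeta_e)$. At each site $\zeta_x$ and $\omega_x$ are exchanged at the Metropolis rate for a translation invariant, finite-range Hamiltonian $\mathcal H(\omega)$.
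\end{enumerate}
\end{definition}

The next lemma is Holley's free energy argument \cite{Hol}. We include the proof because our rates may vanish.

\begin{lem}\label{lem_holley}
Let $L'$ be the sum of all translates of finitely many terms $a(\eta)(f(\iota\eta)-f(\eta))$. Here each $\iota$ is a local involution, and each $a\geq0$ is a local rate in detailed balance for one translation invariant, finite-range Hamiltonian $\mathcal H$. If $\mu$ is translation invariant and $\mu(L'f)=0$ for all local $f$, then each measure $a\mu$ is invariant under the corresponding $\iota$.
\end{lem}

\begin{proof}
Let $p$ be the marginal of $\mu$ on $\Lambda_\ell$ and let $u=pe^{\mathcal H_{\Lambda_\ell}}$. Let $j(\gamma,\gamma')$ be the flow under $\mu$ from the pattern $\gamma$ to the pattern $\gamma'$. Inflow and outflow balance at each pattern. Hence the flow stays in the support of $p$, and
\[
\sum_{\gamma,\gamma'}j(\gamma,\gamma')\log\frac{u(\gamma')}{u(\gamma)}=0.
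\]
A move whose range meets the boundary of $\Lambda_\ell$ contributes at most $c\sum p(\gamma)u(\gamma')/u(\gamma)\leq c$, since $\gamma'$ differs from $\gamma$ only at boundedly many given sites. By detailed balance, an interior move contributes minus the relative entropy of $ap$ with respect to $(ap)\circ\iota$. This relative entropy is nonnegative and increases with the box. Let $D_k$ be its value for a given move at the origin and the box $\Lambda_k$. Translation invariance gives $D_k|\Lambda_{\ell-k}|\leq c\ell^{d-1}$, and letting $\ell\to\infty$ shows that $D_k=0$ for every large $k$.
\end{proof}

\begin{prop}\label{prop_ex}
The models of Definition~\ref{def_ex} satisfy Assumption~\ref{as_gas} with the following coefficients.
\begin{enumerate}
\item $\Phi(\xi)=(2\xi-1)_+/\xi$ and $\sigma(\xi)=(1-\xi)\Phi(\xi)$, so that $\Sigma(v)=v(1-v)/(2-v)$.
\item $\Phi(\xi)=c_+\max(\xi,0)+c_-\min(\xi,0)$ and $\sigma(\xi)=|\Phi(\xi)|(1-|\xi|)$.
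\item $\Phi(0)=0$, $\Phi(2)=1$, and for $\xi\in(0,2)$ the value $\Phi(\xi)$ is the unique $v$ with $\xi\in v+\partial p(\log\frac v{1-v})$. Here $p$ is the pressure of $\mathcal H$ as a function of the chemical potential. The mobility is $\sigma=\Phi(1-\Phi)$.
\end{enumerate}
The first two models satisfy (A), and the third satisfies (C).
\end{prop}

In the third model each first-order transition of $\mathcal H$ is a plateau of $\Phi$. This includes the Ising model below its critical temperature in every dimension $d\geq2$.

\begin{proof}
Condition (G) holds with $h=\eta_{-1}\eta_0+\eta_0\eta_1-\eta_{-1}\eta_0\eta_1$, with $h=c_+\one_{\{\eta_0=1\}}-c_-\one_{\{\eta_0=-1\}}$, and with $h=\zeta_0$, respectively. Let $\mu$ be as in (E).

\textbf{The FEP}. The moves $1101\leftrightarrow1011$ preserve the number of pairs $00$, and the remaining moves $1100\to1010$ and $0011\to0101$ decrease it. Applying stationarity to $(1-\eta_0)(1-\eta_1)$ shows that $1100$ and $0011$ have probability zero. So $\mu$ is stationary for the moves $1101\leftrightarrow1011$ alone, and by Lemma~\ref{lem_holley} it is invariant under them.

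A configuration containing both $11$ and $00$ contains some word $11(01)^k00$ or its mirror image. For $k\geq1$ one move turns this word into $1011(01)^{k-1}00$, so by induction it has probability zero. If there is no $11$, then $\bar n\leq1/2$ and $h_x=r_x^e=0$ for all $x$. If there is no $00$, the gaps between consecutive particles have length one or two, and the moves transpose adjacent gaps. Conditionally on this event and on $\eta_0=1$, de Finetti's theorem shows that the gaps to the right are i.i.d.\ given the frequency $a$ of gaps of length one. Therefore
\[
\bar n=\frac1{2-a},\qquad\bar h=\bar n\big(1-(1-a)^2\big)=a,\qquad\bar r^e=\bar n\,a(1-a),
\]
which is (E). Condition (A) holds with $P=[0,1/2]$.

\textbf{Melting and annihilation}. Applying stationarity to $|\eta_0|$ shows that opposite particles are a.s.\ never adjacent. By Lemma~\ref{lem_holley}, $\mu$ is invariant under exchanging a positive particle with an adjacent hole, and likewise for negative particles if $c_->0$. A closest pair of opposite particles is joined by a path of holes, along which the positive particle can be moved. Hence a.s.\ only one species is present. If this species is mobile, the configuration is exchangeable and so is a mixture of Bernoulli measures. If it is immobile, then $h_x=r_x^e=0$ for all $x$. This gives (E). Condition (A) holds with $P=\{0\}$ if $c_->0$, and with $P=[-1,0]$ otherwise.

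\textbf{The lattice gas with a diffusing layer}. By Lemma~\ref{lem_holley}, $\mu$ is invariant under finite permutations of $\zeta$ with $\omega$ fixed. Given $\omega$ and $\bar\zeta=v$, the layer is therefore Bernoulli with parameter $v$, so $\bar h=v$ and $\bar r^e=v(1-v)$. Local moves do not change $\bar\zeta$. Thus detailed balance for the exchange at the origin holds conditionally on $\bar\zeta=v$, and it reads
\[
v\,e^{-\delta\mathcal H}\,\mu\big(\omega_0=0\,\big|\,v,(\omega_x)_{x\neq0}\big)=(1-v)\,\mu\big(\omega_0=1\,\big|\,v,(\omega_x)_{x\neq0}\big),
\]
where $\delta\mathcal H$ is the energy of adding a particle at the origin. If $v\in\{0,1\}$, then $\omega\equiv v$. Otherwise $\omega$ has a translation invariant Gibbs law with chemical potential $\lambda=\log\frac v{1-v}$. The ergodic components of such a law are Gibbs measures, and their densities belong to $\partial p(\lambda)$ \cite[Chapters~14--16]{Geo}. So $\bar n\in v+\partial p(\lambda)$. The graph $\partial p$ is maximal monotone, takes values in $(0,1)$, and has limits $0$ and $1$ at $\mp\infty$. Hence $\Phi$ is well defined, nondecreasing, and $1$-Lipschitz, and (E) and (C) follow.
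\end{proof}

\section{The skeleton equation}\label{sec_skel}

We first compare weak solutions with smooth solutions in $H^{-1}$. We then prove uniqueness under (A), and finally construct the feedback controls needed for the lower bound.

\subsection{Stability in $H^{-1}$}
Extend $\Phi$ to $\R$ with slope one outside $\cI$. Let $\Phi_\nu$ be a mollification of $\Phi$ at scale $\nu$ plus $\nu\arctan$, and let $\rho_0^\nu$ be a mollification of $\rho_0$. Let $\cF(t,x,v)$ be smooth, bounded, and have bounded derivatives. The uniformly parabolic problem
\begin{equation}\label{smooth}
\partial_t\tilde\rho=\Delta\tilde w-\nabla\cdot\tilde F,\qquad\tilde w=\Phi_\nu(\tilde\rho),\qquad\tilde F=\cF(t,x,\tilde w),\qquad\tilde\rho(0)=\rho_0^\nu
\end{equation}
has a smooth real-valued solution \cite[Chapter~V]{LSU}. Testing the equation with $\tilde w$ gives, uniformly in $\nu\in(0,1)$,
\begin{equation}\label{energy}
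\sup_{t\leq T}\norm{\tilde\rho(t)}^2_{L^2(\TT^d)}+\norm{\nabla\tilde w}^2\leq c\big(1+\norm{\tilde F}^2\big).
\end{equation}

\begin{lem}\label{lem_H}
Let $\rho$ be a weak solution with flux $F$, let $w=\Phi(\rho)$, and let $\tilde\rho$ solve \eqref{smooth}. If $|F-\tilde F|\leq K|w-\tilde w|+R$ for a constant $K$ and some $R\in L^2(Q)$, then
\[
\norm{w-\tilde w}^2\leq c_K\big(\norm{R}^2+o_\nu(1+\norm{\tilde F})\big),
\]
where $o_\nu\to0$ as $\nu\to0$ and $o_\nu$ depends only on $\nu$, $\Phi$, and $\rho_0$. Furthermore, $w\in L^2([0,T];H^1(\TT^d))$.
\end{lem}

\begin{proof}
The difference $z=\rho-\tilde\rho$ has mean zero, and both $z$ and $\partial_t(-\Delta)^{-1}z$ belong to $L^2(Q)$. Hence
\[
\frac12\frac{d}{dt}\norm{z}^2_{H^{-1}}=-\int_{\TT^d}z(w-\tilde w)+\int_{\TT^d}(F-\tilde F)\cdot\nabla(-\Delta)^{-1}z.
\]
Let $\epsilon_\nu=\norm{\Phi-\Phi_\nu}_\infty$, which tends to zero. Since $\Phi$ is nondecreasing and Lipschitz,
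\[
z(w-\tilde w)\geq c^{-1}|w-\tilde w|^2-c\epsilon_\nu^2-\epsilon_\nu|z|.
\]
The estimate follows from Young's inequality, Gr\"onwall's inequality, and \eqref{energy}. For the last claim, take $K=0$ and smooth fluxes $\tilde F\to F$ that do not depend on $v$, and use \eqref{energy} again.
\end{proof}

\subsection{Uniqueness in the presence of an absorbing phase}
In this subsection we assume (A). Let $\rho$ be a weak solution with flux $\sqrt{\sigma(\rho)}g$, and set
\[
w=\Phi(\rho),\qquad G=\nabla w-\sqrt{\sigma(\rho)}g,\qquad q(\xi)=(\xi-k_+)_+-(k_--\xi)_+.
\]
Then $\partial_t\rho=\nabla\cdot G$, and $G=0$ a.e.\ on $\{\rho\in P\}=\{w=0\}$. Off this set we write $\nabla\rho=\nabla w/\Phi'(\rho)$. We have $\sigma\leq c|q|\leq c|\Phi|$. For $t<0$ we extend $\rho$ by $\rho_0$ and $G$ by zero, and every product with $G$ is understood to vanish where $G$ does.

\begin{lem}\label{lem_entropy}
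The following inequalities hold in distributions on $(-\infty,T)\times\TT^d$. If $\psi$ is Lipschitz and nondecreasing and $B'=\psi\circ\Phi$, then
\begin{equation}\label{E1}
\partial_tB(\rho)\leq\nabla\cdot(\psi(w)G)-\psi'(w)\nabla w\cdot G.
\end{equation}
If $k\in P$, then
\begin{equation}\label{E2}
\partial_t(\rho-k)_+\leq\nabla\cdot(\one_{\{w>0\}}G)\quad\text{and}\quad\partial_t(k-\rho)_+\leq-\nabla\cdot(\one_{\{w<0\}}G).
\end{equation}
\end{lem}

\begin{proof}
By convexity, $B(\rho(t))-B(\rho(t-\tau))\leq\psi(w(t))\,\nabla\cdot\int_{t-\tau}^tG$. Both sides vanish for $t<0$, and $w(t)\in H^1$ for a.e.\ $t>0$. Multiplying by a nonnegative test function, dividing by $\tau$, and letting $\tau\to0$ proves \eqref{E1}.

Take $\psi(v)=\min(1,v_+/\ve)$, and then its translate $\psi(v+\ve)$. In both cases Young's inequality gives
\[
-\psi'(w)\nabla w\cdot G\leq\tfrac14\psi'(w)\sigma(\rho)|g|^2\leq c|g|^2\one_{\{0<|w|<\ve\}},
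\]
which tends to zero in $L^1$. Therefore the two distributions
\[
m_\pm=\nabla\cdot(\one_{\{w>0\}}G)-\partial_t(\rho-k_\pm)_+
\]
are nonnegative. The function $u=(\rho-k_-)_+-(\rho-k_+)_+$ satisfies $\partial_tu=m_+-m_-\leq m_+$. After mollifying and using $m_+\geq0$, we obtain $\partial_t(u-a)_+\leq m_+$ for every $a\in\R$. The first inequality in \eqref{E2} now follows from
\[
(\rho-k)_+=(\rho-k_+)_++\big(u-(k-k_-)\big)_+ .
\]
The second follows by subtracting the equation.
\end{proof}

For the FEP we have $w\geq0$, so \eqref{E2} shows that $(1/2-\rho)_+$ is nonincreasing in time.

\begin{thm}\label{thm_unique}
Assume (A) and let $g\in L^2(Q)^d$. For $i\in\{1,2\}$, let $\rho_i$ be a weak solution with flux $\sqrt{\sigma(\rho_i)}g$ and initial datum $\rho_{0,i}$. Then, for every $t\in[0,T]$,
\[
\norm{(\rho_1(t)-\rho_2(t))_+}_{L^1(\TT^d)}\leq\norm{(\rho_{0,1}-\rho_{0,2})_+}_{L^1(\TT^d)}.
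\]
\end{thm}

\begin{proof}
\textbf{The entropy}. For $\delta\in(0,1/2)$, let $\kappa^\delta\leq c/\delta$ be a smooth probability density that is symmetric about $1$ and supported in $[1-\delta,1+\delta]$. Define
\[
U(\xi,\xi')=\int\big(\xi+(\lambda-1)q(\xi)-\xi'\big)_+\kappa^\delta(\lambda)\,d\lambda .
\]
Then $|U-(\xi-\xi')_+|\leq c\delta$, and $U=(\xi-\xi')_+$ when $q(\xi)q(\xi')\leq0$. When $q(\xi)q(\xi')>0$, we have $U=\int(\lambda q(\xi)-q(\xi'))_+\kappa^\delta(\lambda)\,d\lambda$, and its second derivatives are
\begin{equation}\label{hess}
U_{11}=\lambda^2m,\quad U_{12}=-\lambda m,\quad U_{22}=m,\qquad\text{where }\lambda=\frac{q(\xi')}{q(\xi)}\text{ and }m=\frac{\kappa^\delta(\lambda)}{|q(\xi)|}.
\end{equation}
Elsewhere we set $m=U_{11}=U_{12}=U_{22}=0$.

If $k\notin P$, the first derivatives $U_1$ and $U_2$ with one argument fixed at $k$ are Lipschitz in the other argument and constant near $P$. They are therefore Lipschitz functions of $\Phi$. Moreover, $U_1(\cdot,k)$ and $U_2(k,\cdot)$ are nondecreasing. Using \eqref{E1} for $k\notin P$ and \eqref{E2} for $k\in P$, we obtain for every $k\in\cI$ that
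\begin{equation}\label{E3}
\begin{aligned}
\partial_tU(\rho_1,k)&\leq\nabla\cdot(U_1G_1)-U_{11}\nabla\rho_1\cdot G_1,\\
\partial_tU(k,\rho_2)&\leq\nabla\cdot(U_2G_2)-U_{22}\nabla\rho_2\cdot G_2 .
\end{aligned}
\end{equation}
Write $b_i=\sqrt{\sigma(\rho_i)}$. Since $mb_i^2\leq c/\delta$, Young's inequality gives
\begin{equation}\label{E4}
-U_{ii}\nabla\rho_i\cdot G_i\leq-c^{-1}m|\nabla\rho_i|^2+c\delta^{-1}|g|^2.
\end{equation}
By \eqref{E3} and \eqref{E4}, the integral of $m|\nabla\rho_i|^2$ against a fixed nonnegative test function is bounded uniformly in $k$.

\textbf{The doubling of variables}. From now on $\rho_1$ and its related quantities are evaluated at $(t,x)$, and those of $\rho_2$ at $(t',x')$. We write $g_1=g(t,x)$ and $g_2=g(t',x')$. Let
\[
\phi=\chi(t)\,\jmath^\tau(t-t')\,\jmath^\ve(x-x'),
\]
where $0\leq\chi\in C_c^\infty((-\infty,T))$ and $\jmath^\tau,\jmath^\ve$ are standard mollifiers. Test the first inequality of \eqref{E3} with $\phi$, taking $k=\rho_2(t',x')$, and test the second with $\phi$, taking $k=\rho_1(t,x)$. Integrate over the remaining variables and add.

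The region $\{tt'<0\}$ lies within distance $\tau$ of time zero. By \eqref{E4}, it contributes at most $o(1)$ to the right-hand side as $\tau\to0$ with $\ve$ and $\delta$ fixed. In the region $\{t,t'>0\}$ we use $\nabla_x\phi=-\nabla_{x'}\phi$ and integrate by parts:
\[
-\int U_1G_1\cdot\nabla_x\phi\,dx'=-\int\phi\,U_{12}\nabla\rho_2\cdot G_1\,dx'.
\]
This is legitimate because either $G_1=0$, or $\rho_1\notin P$ and $U_1$ is a Lipschitz function of $w_2(t',\cdot)\in H^1$. The term with $U_2G_2$ is treated symmetrically. All resulting terms are absolutely integrable by the bound following \eqref{E4} and the Cauchy--Schwarz inequality. With \eqref{hess} we find that
\begin{equation}\label{doubled}
-\int\chi'\jmath^\tau\jmath^\ve\,U(\rho_1,\rho_2)\leq o(1)-\int_{\{t,t'>0\}}\phi\,m\,X\cdot(\lambda G_1-G_2),\qquad X=\lambda\nabla\rho_1-\nabla\rho_2 .
\end{equation}

\textbf{The error term}. Where $m\neq0$, we have $\lambda G_1-G_2=\Phi'(\rho_1)X+Y$ for
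\[
Y=\big(\Phi'(\rho_1)-\Phi'(\rho_2)\big)\nabla\rho_2-(\lambda b_1-b_2)g_1-b_2(g_1-g_2).
\]
Since $\Phi'(\rho_1)\geq c^{-1}$, it follows that $-mX\cdot(\lambda G_1-G_2)\leq cm|Y|^2$. On the same set, $|\rho_1-\rho_2|=|\lambda-1||q(\rho_1)|$ and $b_i^2\leq c|q(\rho_1)|$. The $1/2$-H\"older continuity of $\Phi'$ and $\sqrt\sigma$ therefore gives
\[
|\Phi'(\rho_1)-\Phi'(\rho_2)|^2+|\lambda b_1-b_2|^2\leq c|\lambda-1||q(\rho_1)|.
\]
Set $\Gamma_\delta(\xi,\xi')=|\lambda-1|\kappa^\delta(\lambda)$ if $q(\xi)q(\xi')>0$, and $\Gamma_\delta=0$ otherwise. We have shown that
\[
m|Y|^2\leq c\,\Gamma_\delta(\rho_1,\rho_2)\big(|\nabla w_2|^2+|g_1|^2\big)+c\delta^{-1}|g_1-g_2|^2 .
\]

The function $\Gamma_\delta$ is continuous in each variable separately, and $\Gamma_\delta\leq c\one_{\{0<|\xi-\xi'|<c\delta\}}$. We let $\tau\to0$ and then $\ve\to0$ in \eqref{doubled}. Translations are continuous in $L^1$ and $L^2$, so dominated convergence gives
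\[
-\int\chi'\,U(\rho_1,\rho_2)\leq c\int_Q\chi\,\one_{\{0<|\rho_1-\rho_2|<c\delta\}}\big(|\nabla w_2|^2+|g|^2\big),
\]
with all functions now evaluated at $(t,x)$. The right-hand side vanishes as $\delta\to0$. Thus $\norm{(\rho_1-\rho_2)_+}_{L^1(\TT^d)}$ is essentially nonincreasing on $(-\infty,T)$. Weak continuity in time and weak lower semicontinuity give the claim for every $t$.
\end{proof}

\subsection{Approximation by feedback controls}
Fix a compact interval $J$ that contains $\Phi(\cI)$ and the range of $h$, and let $\mathbb G=L^2(Q;C(J;\R^d))$. For $\cG\in\mathbb G$, a \emph{$\cG$-solution} is a weak solution $\hat\rho$ with flux $\sqrt{\sigma(\hat\rho)}\,\cG(t,x,\Phi(\hat\rho))$. Its \emph{cost} is $\frac14\norm{\cG(\cdot,\Phi(\hat\rho))}^2$. The existence of $\cG$-solutions follows from Proposition~\ref{prop_tilt} below.

\begin{thm}\label{thm_approx}
Assume (A) or (C), and let $I_{\rho_0}(\rho,W)<\infty$. There exist $\cG_m\in\mathbb G$ with the following property. For every choice of $\cG_m$-solutions $\hat\rho_m$ with currents $\hat W_m$, the pairs $(\hat\rho_m,\hat W_m)$ converge to $(\rho,W)$ in $\mathcal X$, and their costs converge to $I_{\rho_0}(\rho,W)$. Under (C) the $\cG_m$ are continuous.
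\end{thm}

\begin{proof}
Let $g$ be the optimal control in \eqref{rate}, which vanishes where $\sigma(\rho)=0$. Under (A) we take $\cG_m=g$ and apply Theorem~\ref{thm_unique}.

Assume (C), and write $w=\Phi(\rho)$ and $F=\sqrt{\sigma(\rho)}g$. It suffices to arrange that
\begin{equation}\label{goal}
\hat w_m:=\Phi(\hat\rho_m)\to w\ \text{ in }L^1(Q)\quad\text{and}\quad\cG_m(\cdot,\hat w_m)\to g\ \text{ in }L^2(Q).
\end{equation}
Indeed, each Fourier coefficient of the current then converges uniformly in time, and the current determines the density.

\textbf{The feedback}. Let $\vartheta$ be smooth and nondecreasing, with $\vartheta=0$ on $(-\infty,1]$ and $\vartheta=1$ on $[2,\infty)$. For small $\beta>0$ define
\[
\Theta(u,v)=\vartheta\Big(\frac{s(u)}\beta\Big)\,\vartheta\Big(\frac{4s(v)}{s(u)}\Big),
\]
with $\Theta=0$ if $s(u)\leq\beta$. This function is smooth and compactly supported in $\R^2$.

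Choose smooth fields $F^j\to F$ in $L^2(Q)$. Let $(\rho_1,w_1)$ solve \eqref{smooth} with the flux $F_1=F^j$. Let $(\rho_2,w_2)$ solve \eqref{smooth} with
\[
\cF(t,x,v)=\Theta(w_1(t,x),v)F^j(t,x),
\]
and denote its flux by $F_2$. Finally, let $\cG=\cF/\sqrt{\Sigma(v)}$, with $\cG=0$ where $s(v)\leq\beta/4$. This is a continuous function.

We will let $\nu\to0$, then $j\to\infty$, and then $\beta\to0$. By Lemma~\ref{lem_H} with $K=0$, the first two limits give $w_1\to w$ in $L^2(Q)$. The supremum of $\cF$ and its Lipschitz constant in $v$ do not depend on $\nu$. Lemma~\ref{lem_H} with $R=0$ therefore gives, uniformly over $\cG$-solutions $\hat\rho$,
\begin{equation}\label{hatw}
\norm{\Phi(\hat\rho)-w_2}\to0\quad\text{as }\nu\to0.
\end{equation}

\textbf{The localized contraction}. Let $\varphi(v)=\vartheta(s(v)/3\beta)$, let $Z'=\varphi\circ\Phi_\nu$, and let $G_i=\nabla w_i-F_i$. Let $\sgn_\ve$ be the piecewise linear approximation of the sign function at scale $\ve$. Multiply the equation for $\rho_i$ by $\varphi(w_i)\sgn_\ve(w_1-w_2)$, subtract, and integrate.

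For small $\ve$, we have $F_2=F_1$ wherever $|w_1-w_2|<\ve$ and $\varphi(w_2)\neq0$. So on $\{|w_1-w_2|<\ve\}$,
\[
\varphi(w_1)G_1-\varphi(w_2)G_2=\varphi(w_2)\nabla(w_1-w_2)+(\varphi(w_1)-\varphi(w_2))G_1 .
\]
The term containing $\sgn_\ve'$ is then at most $c\int_{\{|w_1-w_2|<\ve\}}|\nabla(w_1-w_2)||G_1|$, which vanishes as $\ve\to0$. Since $Z(\rho_1)-Z(\rho_2)$ has the sign of $w_1-w_2$ wherever it is nonzero, we obtain
\begin{equation}\label{kato}
\sup_{t\leq T}\norm{Z(\rho_1)-Z(\rho_2)}_{L^1(\TT^d)}\leq c\sum_{i=1}^2\int_Q|\varphi'(w_i)|\big(|\nabla w_i|^2+|F_i|^2\big).
\end{equation}

\textbf{The cutoff terms}. Let $\psi$ be the primitive of $|\varphi'|$ that vanishes on $\{s\geq6\beta\}$, so that $|\psi|\leq1$. Let $B\geq0$ be the primitive of $\psi\circ\Phi_\nu$ that vanishes where $\psi\circ\Phi_\nu$ does. Testing the equation for $\rho_i$ with $\psi(w_i)$ yields
\[
\int_Q|\varphi'(w_i)||\nabla w_i|^2\leq2\int_{\TT^d}B(\rho_0^\nu)+\int_Q|\varphi'(w_i)||F_i|^2 .
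\]
We have $\limsup_{\nu\to0}\int B(\rho_0^\nu)\leq|\{\xi\in\cI\colon s(\Phi(\xi))\leq6\beta\}|$, which vanishes as $\beta\to0$ by (C).

For both $i=1$ and $i=2$, the definition of $\Theta$ shows that $\varphi'(w_i)F_i\neq0$ forces $\beta\leq s(w_1)\leq24\beta$. Since $|\varphi'|\leq c/\beta$ and $|F|^2\leq cs(w)|g|^2$,
\[
\limsup_{j\to\infty}\limsup_{\nu\to0}\int_Q|\varphi'(w_i)||F_i|^2\leq\frac c\beta\int_{\{\beta\leq s(w)\leq24\beta\}}|F|^2\leq c\int_{\{\beta\leq s(w)\leq24\beta\}}|g|^2 .
\]
This also vanishes as $\beta\to0$. Hence the right-hand side of \eqref{kato} tends to zero in the iterated limit.

\textbf{Conclusion}. Let $A$ be a primitive of $\varphi$. It is $1$-Lipschitz and satisfies
\[
|A(w_1)-A(w_2)|\leq c|Z(\rho_1)-Z(\rho_2)|\quad\text{and}\quad|v-v'|\leq|A(v)-A(v')|+c\beta\ \text{ for }v,v'\in\Phi(\cI).
\]
Together with \eqref{hatw} and $w_1\to w$, this shows that $\Phi(\hat\rho)\to w$ in $L^1(Q)$ in the iterated limit, uniformly over $\cG$-solutions. In the same limit,
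\[
\tilde g:=\vartheta\big(s(w_1)/\beta\big)\,F^j/\sqrt{\Sigma(w_1)}\to g\quad\text{in }L^2(Q).
\]
Choose parameters $(\beta_m,j_m,\nu_m)$ along which these two convergences and $w_1\to w$ all hold, and let $\cG_m$ be the corresponding feedback. Then
\[
\cG_m(\cdot,\hat w_m)=\tilde g\ \vartheta\Big(\frac{4s(\hat w_m)}{s(w_1)}\Big)\sqrt{\frac{\Sigma(w_1)}{\Sigma(\hat w_m)}} ,
\]
where the factor multiplying $\tilde g$ is taken to be zero unless $s(w_1)>\beta_m$. This factor is uniformly bounded by (C), and it converges to one in measure on $\{s(w)>0\}$. Since $g=0$ off that set, \eqref{goal} follows.
\end{proof}

\section{The large deviations principle}\label{sec_ldp}

We call a sequence of path measures $\QQ_N$, possibly defined only along a subsequence, \emph{admissible} if its relative entropy satisfies $\Ent(\QQ_N|\PP_N)\leq cN^d$. We will identify the limits of admissible sequences, and then construct sequences with prescribed limits.

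For bounded predictable weights $\theta_{x,\alpha}(t)$, the process
\[
M_t^\theta=\exp\Big(\sum_{\text{moves up to }t}\theta_{x,\alpha}-N^2\int_0^t\sum_{x,\alpha}c_x^\alpha\big(e^{\theta_{x,\alpha}}-1\big)\Big)
\]
is a mean-one $\PP_N$-martingale. The entropy inequality gives, for weights $\theta^1,\dots,\theta^m$ and for every event $A$,
\begin{align}
\E_{\QQ_N}\Big[\max_{k\leq m}\log M_T^{\theta^k}\Big]&\leq\Ent(\QQ_N|\PP_N)+\log m,\label{ent1}\\
\QQ_N(A)\log\frac1{\PP_N(A)}&\leq\Ent(\QQ_N|\PP_N)+\log2.\label{ent2}
\end{align}

Partition the lattice torus into boxes with sides between $\sqrt N$ and $2\sqrt N$, and partition $\TT^d$ into the corresponding cells. Let $h^N$ and $r^{e,N}$ be the functions on $Q$ that equal, on each cell, the averages of $h_x$ and $r_x^e$ over the box.

Let $V$ be a vector field that is smooth in time and a trigonometric polynomial in space, and take $\theta_{x,\alpha}=N^{-1}V(t,(x+e_\alpha/2)/N)\cdot e_\alpha$. A Taylor expansion, (G), and a summation by parts show that
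\begin{equation}\label{expand}
N^{-d}\log M_T^\theta=W_T^N(V_T)-\int_0^TW_t^N(\partial_tV)\,dt-\int_Q\Big(h^N\nabla\cdot V+\frac12\sum_er^{e,N}(V\cdot e)^2\Big)+o(1),
\end{equation}
where the error is uniform over trajectories.

\subsection{The limits of admissible sequences}

\begin{lem}\label{lem_tight}
Under an admissible sequence, the laws of $(\pi^N,W^N)$ are tight on $\mathcal X$. Every limit $(\rho,W)$ is a.s.\ continuous, $\rho_t$ has an $\cI$-valued density, $W_0=0$, and $\rho_t=\rho_0-\nabla\cdot W_t$.
\end{lem}

\begin{proof}
Let $V$ be independent of time and let $\lambda,a>0$. The expansion \eqref{expand} for $\pm\lambda V$ on a time interval of length $\delta$ and Doob's inequality give, for large $N$,
\[
\PP_N\Big(\sup_{t\leq t'\leq t+\delta}|W_{t'}^N(V)-W_t^N(V)|>a\Big)\leq2\exp\big(-N^d(\lambda a-c_V\delta(\lambda+\lambda^2))\big).
\]
As $\lambda$ is arbitrary, \eqref{ent2} shows that each coefficient of $W^N$ is tight with continuous limits. For $\phi=e^{2\pi\mathrm i k\cdot x}$ we have the exact identity
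\[
\pi_t^N(\phi)-\pi_0^N(\phi)=W_t^N(V^N),\qquad V_l^N=2\mathrm iN\sin(\pi k_l/N)\,\phi\to\partial_l\phi .
\]
The remaining claims follow from this identity and from $n_x\in\cI$.
\end{proof}

\begin{prop}\label{prop_replace}
Suppose that $(\pi^N,W^N)$ converges in law to $(\rho,W)$ under an admissible sequence. Then, jointly with this convergence, $h^N\to\Phi(\rho)$ and $r^{e,N}\to\sigma(\rho)$ in law in $L^1(Q)$.
\end{prop}

\begin{proof}
Write $[u]_N=\E_{\QQ_N}\frac1T\int_0^TN^{-d}\sum_xu_x(\eta_t)\,dt$. On local functions, $[\cdot]_N$ converges along a subsequence to a translation invariant probability measure $\mu$. It suffices to argue along such subsequences.

\textbf{The one-block estimate}. For a local function $f$ and $|\ve|\leq1$, let $\theta$ be the increment of $\ve\sum_xf_x$ under the move. Dividing \eqref{ent1} by $N^{d+2}$ gives
\[
-\ve[Lf]_N\leq c\ve^2+cN^{-2}.
\]
Letting $N\to\infty$ and then $\ve\to0$ from either side, we find that $\mu(Lf)=0$. By (E) and the ergodic theorem,
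\begin{equation}\label{oneblock}
\lim_{\ell\to\infty}\lim_{N\to\infty}\Big[|h^\ell-\Phi(n^\ell)|+\sum_e|(r^e)^\ell-\sigma(n^\ell)|\Big]_N=0.
\end{equation}

\textbf{The two-block estimate}. Fix $\ell\in\mathbb N$, $\ve\in(0,1)$, and $z\in\Z^d$ with $|z|_\infty\leq2\ve N$. Define
\[
(Du)_x=u_{x+z}^\ell-u_x^\ell\quad\text{and}\quad\mathcal A=D^*(-N^2\Delta)^{-1}D,
\]
where $\Delta$ is the lattice Laplacian. Let $\langle\cdot,\cdot\rangle$ be the unnormalized $\ell^2$-product. For a frequency $k$ with $|k|_\infty\leq N/2$, the symbols of $D^*D$ and $-N^2\Delta$ are at most $c\ve^2|k|^2$ and at least $16|k|^2$, respectively. Hence $0\leq\mathcal A\leq c\ve^2$, and
\begin{equation}\label{Abounds}
0\leq\langle n,\mathcal An\rangle\leq c\ve^2N^d,\qquad N^2\sum_{x,e}|\nabla_e\mathcal An|_x^2=2\langle\mathcal An,D^*Dn\rangle\leq c\ve^2N^d .
\end{equation}
We also have the pointwise bound $|\nabla_e\mathcal An|\leq c/N$. To see this, note that $\mathcal An=(-N^2\Delta)^{-1}D^*Dn$ with $D^*Dn$ bounded. Two simple random walks started at neighboring sites of the torus can be coupled by reflection in expected time at most $cN$, so $\norm{\nabla_e\Delta^{-1}u}_\infty\leq cN\norm{u}_\infty$ for every $u$ of mean zero.

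A move from $x$ to $x+e$ changes $\langle n,\mathcal An\rangle$ by $2(\nabla_e\mathcal An)_x+a_e$, where
\[
0\leq a_e=\langle\delta_e-\delta_0,\mathcal A(\delta_e-\delta_0)\rangle\leq N^{-2}\langle D\delta_0,D\delta_0\rangle\leq4N^{-2}|\Lambda_\ell|^{-1}.
\]
By (G) and a summation by parts,
\[
N^2\sum_{x,e}r_x^e(\nabla_e\mathcal An)_x=\langle h,N^2\Delta\mathcal An\rangle=-\langle Dh,Dn\rangle .
\]
Let $\theta$ be the increment of $\ve^{-1}\langle n,\mathcal An\rangle$. For large $N$ we have $|\theta|\leq1$, so $e^\theta-1\leq\theta+\theta^2$. With \eqref{Abounds} this gives
\[
\log M_T^\theta\geq\frac2\ve\int_0^T\langle Dh,Dn\rangle\,dt-cN^d\Big(1+\frac1{\ve|\Lambda_\ell|}\Big).
\]
By \eqref{ent1}, we conclude that $[Dh\,Dn]_N\leq c\ve+c|\Lambda_\ell|^{-1}$ uniformly in $z$. Combined with \eqref{oneblock}, this yields
\begin{equation}\label{twoblock}
\limsup_{\ell\to\infty}\limsup_{N\to\infty}\max_{|z|_\infty\leq2\ve N}\Big[\big(\Phi(n^\ell_{\cdot+z})-\Phi(n^\ell)\big)\big(n^\ell_{\cdot+z}-n^\ell\big)\Big]_N\leq c\ve .
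\end{equation}

\textbf{Conclusion}. If $Y$ and $Y'$ are i.i.d.\ and $\cI$-valued, the monotonicity and Lipschitz continuity of $\Phi$ give
\[
\E|\Phi(Y)-\Phi(\E Y)|^2\leq c\,\E\big[(\Phi(Y)-\Phi(\E Y))(Y-\E Y)\big]=\tfrac c2\,\E\big[(\Phi(Y)-\Phi(Y'))(Y-Y')\big].
\]
Apply this to $Y=n_y^\ell$ with $y$ uniform in $x+\Lambda_{\ve N}$, for which $\E Y=n_x^{\ve N}+O(\ell/\ve N)$. Let $w^{N,\ve}_y$ be the average of $\Phi(n_x^{\ve N})$ over $x\in y+\Lambda_{\ve N}$. Jensen's inequality and \eqref{twoblock} show that
\[
\limsup_{\ell\to\infty}\limsup_{N\to\infty}\big[|\Phi(n^\ell)-w^{N,\ve}|^2\big]_N\leq c\ve .
\]

By \eqref{oneblock} and the continuity of $\Sigma$, the fields $h^\ell$ and $(r^e)^\ell$ are therefore close in mean to $w^{N,\ve}$ and $\Sigma(w^{N,\ve})$, in the limit $N\to\infty$, $\ell\to\infty$, $\ve\to0$. Averaging over the boxes of the partition shows that the same is true of $h^N$ and $r^{e,N}$. Finally, let $\iota_\ve$ be the normalized indicator of $[-\ve,\ve]^d$. Jointly with $(\pi^N,W^N)$, the field $w^{N,\ve}$ converges in law to $\iota_\ve*\Phi(\iota_\ve*\rho)$, and this converges to $\Phi(\rho)$ in $L^1(Q)$ as $\ve\to0$.
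\end{proof}

\begin{prop}\label{prop_liminf}
In the setting of Proposition~\ref{prop_replace},
\[
\E\big[I_{\rho_0}(\rho,W)\big]\leq\liminf_{N\to\infty}N^{-d}\Ent(\QQ_N|\PP_N).
\]
\end{prop}

\begin{proof}
By Proposition~\ref{prop_replace}, the right-hand side of \eqref{expand} converges in law to
\[
\mathcal L(V)-\int_Q\sigma(\rho)|V|^2,\qquad\mathcal L(V)=W_T(V_T)-\int_0^TW_t(\partial_tV)\,dt-\int_Q\Phi(\rho)\nabla\cdot V .
\]
Let $(V_k)$ be a countable family containing $0$ whose members with spatial degree at most $m$ are $C^1$-dense among the admitted fields of that degree, for every $m$. By \eqref{ent1}, Fatou's lemma, and monotone convergence, the expectation of
\[
I^*=\sup_k\Big(\mathcal L(V_k)-\int_Q\sigma(\rho)|V_k|^2\Big)
\]
is at most the stated $\liminf$. If $I^*<\infty$, then $|\mathcal L(V)|\leq2\sqrt{I^*}\,\norm{\sqrt{\sigma(\rho)}V}$ for all $V$. The Riesz representation theorem provides $g$ with $\norm{g}^2\leq4I^*$ and $\mathcal L(V)=\int_Q\sqrt{\sigma(\rho)}g\cdot V$. Together with Lemma~\ref{lem_tight}, this says that $g$ is a competitor in \eqref{rate}. Hence $I_{\rho_0}(\rho,W)\leq I^*$.
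\end{proof}

\subsection{The controlled dynamics}

\begin{prop}\label{prop_tilt}
For every $\cG\in\mathbb G$ there is an admissible sequence $\QQ_N$ with the following property. Along any subsequence for which $(\pi^N,W^N)$ converges in law, the limit is a.s.\ a $\cG$-solution together with its current, and $\limsup N^{-d}\Ent(\QQ_N|\PP_N)$ is at most the expected cost of this limit.
\end{prop}

\begin{proof}
Define $\cG_N$ by averaging $\cG$ in $x$ over each cell, and then replacing the result by zero wherever its $C(J)$-norm exceeds $N^{1/4}$. Then $\norm{\cG_N}_{\mathbb G}\leq\norm{\cG}_{\mathbb G}$ and $\cG_N\to\cG$ in $\mathbb G$. Using the configuration at time $t-$, set
\[
g_N=\cG_N(t,x,h^N),\qquad E_N=\frac{g_N}{2\big(\max_er^{e,N}+N^{-1/2}\big)^{1/2}},\qquad\theta_{x,\alpha}=\frac1NE_N\Big(t,\frac xN\Big)\cdot e_\alpha .
\]
Then $|\theta|\leq N^{-1/2}$. Let $d\QQ_N=M_T^\theta\,d\PP_N$, under which each rate is multiplied by $e^{\theta_{x,\alpha}}$. Since $E_N$ is constant on cells,
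\begin{align*}
N^{-d}\Ent(\QQ_N|\PP_N)&=N^{2-d}\,\E_{\QQ_N}\int_0^T\sum_{x,\alpha}c_x^\alpha\big(\theta e^\theta-e^\theta+1\big)\\
&=\frac{1+o(1)}2\,\E_{\QQ_N}\int_Q\sum_er^{e,N}(E_N\cdot e)^2\leq\frac{1+o(1)}4\,\E_{\QQ_N}\norm{g_N}^2 .
\end{align*}
As $\norm{g_N}\leq\norm{\cG}_{\mathbb G}$, the sequence is admissible.

Along a convergent subsequence with limit $(\rho,W)$, Proposition~\ref{prop_replace} shows that, jointly in law in $L^2(Q)$,
\[
g_N\to\cG(\cdot,\Phi(\rho))\quad\text{and}\quad r^{e,N}E_N\to\tfrac12\sqrt{\sigma(\rho)}\,\cG(\cdot,\Phi(\rho)).
\]
The first convergence proves the entropy bound. For a time-independent $V$, the $\QQ_N$-compensator of $W_t^N(V)$ is
\[
\int_0^t\int_{\TT^d}\Big(h^N\nabla\cdot V+\sum_er^{e,N}(E_N\cdot e)(V\cdot e)\Big)+o(1),
\]
and the martingale part has variance $O(N^{-d})$. Passing to the limit gives
\[
W_t=\int_0^t\Big(\sqrt{\sigma(\rho)}\,\cG(\cdot,\Phi(\rho))-\nabla\Phi(\rho)\Big),
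\]
and Lemma~\ref{lem_tight} completes the proof.
\end{proof}

\subsection{The proof of the large deviations principle}

\begin{thm}\label{thm_ldp}
Let Assumptions~\ref{as_gas} and~\ref{as_coef} hold, and let the deterministic initial configurations satisfy $\pi_0^N\to\rho_0$ weakly. Then $I_{\rho_0}$ has compact level sets in $\mathcal X$. For every closed set $C\subseteq\mathcal X$ and every open set $O\subseteq\mathcal X$,
\begin{align*}
\limsup_{N\to\infty}N^{-d}\log\PP_N\big((\pi^N,W^N)\in C\big)&\leq-\inf_CI_{\rho_0},\\
\liminf_{N\to\infty}N^{-d}\log\PP_N\big((\pi^N,W^N)\in O\big)&\geq-\inf_OI_{\rho_0}.
\end{align*}
The rate function vanishes only at the unique weak solution of \eqref{hydro} and its current.
\end{thm}

\begin{proof}
\textbf{The upper bound}. We may assume that the $\limsup$ is finite, and pass to a subsequence that attains it. Let $\QQ_N$ be $\PP_N$ conditioned on $\{(\pi^N,W^N)\in C\}$. Its relative entropy is $-\log\PP_N((\pi^N,W^N)\in C)$, so the sequence is admissible. By Lemma~\ref{lem_tight} it has a limit point, and this limit is supported on $C$. The bound follows from Proposition~\ref{prop_liminf}.

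\textbf{The lower bound}. Let $y\in O$ satisfy $I_{\rho_0}(y)<\infty$, and let $\ve>0$. By Theorem~\ref{thm_approx}, there is $\cG\in\mathbb G$ such that every $\cG$-solution, paired with its current, lies in $O$ and has cost at most $I_{\rho_0}(y)+\ve$. By Lemma~\ref{lem_tight}, the measures of Proposition~\ref{prop_tilt} then satisfy
\begin{equation}\label{recovery}
\QQ_N\big((\pi^N,W^N)\in O\big)\to1\quad\text{and}\quad\limsup_{N\to\infty}N^{-d}\Ent(\QQ_N|\PP_N)\leq I_{\rho_0}(y)+\ve .
\end{equation}
The bound follows from \eqref{ent2}.

\textbf{The rate function}. Suppose that $I_{\rho_0}(y_j)\leq a$ for every $j$. By \eqref{recovery}, there are $N_j\uparrow\infty$ and measures $\QQ_{N_j}$ with relative entropy at most $(a+1/j)N_j^d$, under which $(\pi^{N_j},W^{N_j})$ is within distance $1/j$ of $y_j$ with probability at least $1-1/j$. By Lemma~\ref{lem_tight}, a subsequence of these laws converges. The limit is necessarily a Dirac mass at a limit point $y$ of $(y_j)$, and Proposition~\ref{prop_liminf} gives $I_{\rho_0}(y)\leq a$. So the level sets are compact.

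Finally, $I_{\rho_0}=0$ exactly when $g=0$ is a competitor in \eqref{rate}. By Lemma~\ref{lem_H}, $\Phi(\rho)$ is then the limit of the solutions $\tilde w$ of \eqref{smooth} with $\cF=0$. This determines $\Phi(\rho)$, and hence $W$ and $\rho$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AL} H.~W. Alt and S.~Luckhaus, Quasilinear elliptic-parabolic differential equations, \emph{Math. Z.} 183 (1983).
\bibitem{BDGJL} L.~Bertini, A.~De Sole, D.~Gabrielli, G.~Jona-Lasinio, and C.~Landim, Large deviations of the empirical current in interacting particle systems, \emph{Theory Probab. Appl.} 51 (2007).
\bibitem{MFT} L.~Bertini, A.~De Sole, D.~Gabrielli, G.~Jona-Lasinio, and C.~Landim, Macroscopic fluctuation theory, \emph{Rev. Mod. Phys.} 87 (2015).
\bibitem{BFG} L.~Bertini, A.~Faggionato, and D.~Gabrielli, Large deviation principles for nongradient weakly asymmetric stochastic lattice gases, \emph{Ann. Appl. Probab.} 23 (2013).
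\bibitem{BLM} L.~Bertini, C.~Landim, and M.~Mourragui, Dynamical large deviations for the boundary driven weakly asymmetric exclusion process, \emph{Ann. Probab.} 37 (2009).
\bibitem{BESS} O.~Blondel, C.~Erignoux, M.~Sasada, and M.~Simon, Hydrodynamic limit for a facilitated exclusion process, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 56 (2020).
\bibitem{BES} O.~Blondel, C.~Erignoux, and M.~Simon, Stefan problem for a nonergodic facilitated exclusion process, \emph{Probab. Math. Phys.} 2 (2021).
\bibitem{BL} A.~Bouley and C.~Landim, Dynamical large deviations for boundary driven gradient symmetric exclusion processes in mild contact with reservoirs, arXiv:2402.05816.
\bibitem{BC} H.~Brezis and M.~G. Crandall, Uniqueness of solutions of the initial-value problem for $u_t-\Delta\varphi(u)=0$, \emph{J. Math. Pures Appl.} 58 (1979).
\bibitem{Car} J.~Carrillo, Entropy solutions for nonlinear degenerate problems, \emph{Arch. Ration. Mech. Anal.} 147 (1999).
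\bibitem{CS} L.~Chayes and G.~Swindle, Hydrodynamic limits for one-dimensional particle systems with moving boundaries, \emph{Ann. Probab.} 24 (1996).
\bibitem{DFG} N.~Dirr, B.~Fehrman, and B.~Gess, Conservative stochastic PDE and fluctuations of the symmetric simple exclusion process, arXiv:2012.02126.
\bibitem{DV} M.~D. Donsker and S.~R.~S. Varadhan, Large deviations from a hydrodynamic scaling limit, \emph{Comm. Pure Appl. Math.} 42 (1989).
\bibitem{ESZ} C.~Erignoux, M.~Simon, and L.~Zhao, Mapping hydrodynamics for the facilitated exclusion and zero-range processes, \emph{Ann. Appl. Probab.} 34 (2024).
\bibitem{EZ} C.~Erignoux and L.~Zhao, Stationary fluctuations for the facilitated exclusion process, \emph{Electron. J. Probab.} 29 (2024).
\bibitem{FLM} J.~Farfan, C.~Landim, and M.~Mourragui, Hydrostatics and dynamical large deviations of boundary driven gradient symmetric exclusion processes, \emph{Stochastic Process. Appl.} 121 (2011).
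\bibitem{FG} B.~Fehrman and B.~Gess, Non-equilibrium large deviations and parabolic-hyperbolic PDE with irregular drift, \emph{Invent. Math.} 234 (2023).
\bibitem{Fun} T.~Funaki, Free boundary problem from stochastic lattice gas model, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 35 (1999).
\bibitem{Geo} H.-O. Georgii, \emph{Gibbs Measures and Phase Transitions}, 2nd ed., de Gruyter, 2011.
\bibitem{GH1} B.~Gess and D.~Heydecker, The porous medium equation: large deviations and gradient flow with degenerate and unbounded diffusion, arXiv:2303.11289.
\bibitem{GH2} B.~Gess and D.~Heydecker, The porous medium equation: multiscale integrability in large deviations, arXiv:2602.09547.
\bibitem{GQ} J.~Gravner and J.~Quastel, Internal DLA and the Stefan problem, \emph{Ann. Probab.} 28 (2000).
\bibitem{Hey} D.~Heydecker, Pathological large deviations of the KMP process in dimension $d\geq2$, arXiv:2605.26652.
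\bibitem{Hol} R.~Holley, Free energy in a Markovian model of a lattice spin system, \emph{Comm. Math. Phys.} 23 (1971).
\bibitem{KOV} C.~Kipnis, S.~Olla, and S.~R.~S. Varadhan, Hydrodynamics and large deviation for simple exclusion processes, \emph{Comm. Pure Appl. Math.} 42 (1989).
\bibitem{Kru} S.~N. Kruzhkov, First order quasilinear equations in several independent variables, \emph{Mat. Sb.} 81 (1970).
\bibitem{LSU} O.~A. Ladyzhenskaya, V.~A. Solonnikov, and N.~N. Ural'tseva, \emph{Linear and Quasi-linear Equations of Parabolic Type}, AMS, 1968.
\bibitem{LV} C.~Landim and G.~Valle, A microscopic model for Stefan's melting and freezing problem, \emph{Ann. Probab.} 34 (2006).
\bibitem{Mar} M.~Mariani, A $\Gamma$-convergence approach to large deviations, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 18 (2018).
\bibitem{Ott} F.~Otto, $L^1$-contraction and uniqueness for quasilinear elliptic-parabolic equations, \emph{J. Differential Equations} 131 (1996).
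\bibitem{QRV} J.~Quastel, F.~Rezakhanlou, and S.~R.~S. Varadhan, Large deviations for the symmetric simple exclusion process in dimensions $d\geq3$, \emph{Probab. Theory Related Fields} 113 (1999).
\bibitem{Rez} F.~Rezakhanlou, Hydrodynamic limit for a system with finite range interactions, \emph{Comm. Math. Phys.} 129 (1990).
\bibitem{RPV} M.~Rossi, R.~Pastor-Satorras, and A.~Vespignani, Universality class of absorbing phase transitions with a conserved field, \emph{Phys. Rev. Lett.} 85 (2000).
\bibitem{Var} S.~R.~S. Varadhan, Scaling limits for interacting diffusions, \emph{Comm. Math. Phys.} 135 (1991).
\bibitem{YW} T.~Yamada and S.~Watanabe, On the uniqueness of solutions of stochastic differential equations, \emph{J. Math. Kyoto Univ.} 11 (1971).
\bibitem{Zha} L.~Zhao, Moderate deviations for the facilitated exclusion process in equilibrium, preprint.
\end{thebibliography}

\end{document}
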